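\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theor}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{corollary}[prop]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pf}{\textbf{Proof: }}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{\textbf{On the contact boundaries of higher dimensional Hirzebruch-Jung singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Popescu-Pampu proved that the analytical type of a Hirzebruch-Jung singularity determines the lattice and the simplicial cone which define it, and he asked what structure on its boundary is enough to recover them. We show that the canonical contact structure is enough, in any dimension and for all quotient singularities, isolated or not. Moreover, it characterizes each isolated quotient singularity among all normal isolated singularities. In particular, a normal isolated singularity bounded by the standard contact sphere is smooth. This last statement was known in dimensions 2 (Mumford) and 3 (McLean).
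\end{abstract}

\section{Introduction}

In this paper we show that a Hirzebruch-Jung singularity, and more generally a quotient singularity, can be recognized from the contact structure of its boundary.
\medskip

A \textit{maximal simplicial pair} $(\mathcal{W},\sigma)$ consists of a lattice of rank $d$ and of a rational simplicial cone of dimension $d$. The germ of the associated affine toric variety at its closed orbit is a \textit{Hirzebruch-Jung singularity}. These germs are the quotients of $(\C^d,0)$ by finite abelian groups. The main theorem of Popescu-Pampu \cite{PP} states that the analytical type of the germ determines the pair. Gonz\'alez P\'erez and Gonzalez-Sprinberg \cite{GG} extended it to all toric germs, and the analogous statement for all finite groups is due to Prill \cite{Pr}. All these results start from the analytical structure of the germ.

In dimension 2 the oriented boundary, or link, is sufficient. Question 1 of \cite{PP} asks whether the topology of the boundary also suffices in higher dimensions and, if not, what structure should be added to it. Topology does not suffice (see section \ref{examples}). But the boundary carries a canonical contact structure \cite{Va,CNP}, and it is then called the \textit{contact boundary}.

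Two earlier works on it are close to our problem. Abreu, Macarini and Moreira \cite{AMM} computed contact invariants of Gorenstein lens spaces and found diffeomorphic ones which are not contactomorphic. For lens spaces with fundamental group of prime order, they showed that the canonical contact structure is determined by the diffeomorphism type and the total Chern class. McLean \cite{McL} showed that a non-negative minimal discrepancy can be read on the contact boundary. He deduced that a normal isolated singularity of dimension 3 bounded by the standard contact sphere is smooth, which proved a conjecture of Seidel and extended Mumford's theorem \cite{Mu}. In higher dimensions he obtained this conditionally on Shokurov's conjecture that only smooth points have minimal discrepancy $d-1$. The upper bound $d-1$ was recently proved by Landi \cite{La}; as far as we know, the case of equality is open.

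Our main theorem (see theorem \ref{mthm}) implies, for all $d\geq2$:
\medskip

\textit{Let $(\Zc,0)$ be a quotient singularity. Let $(\X,0)$ be either a quotient singularity or an arbitrary normal isolated singularity. If their contact boundaries are isomorphic, then the two germs are analytically isomorphic.}
\medskip

For non-isolated singularities the boundaries are contact orbifolds. We get the following strengthening of the main theorem of \cite{PP} (corollary \ref{HJ}):
\medskip

\textit{The contact boundary of a Hirzebruch-Jung singularity determines the pair $(\mathcal{W},\sigma)$ up to isomorphism.}
\medskip

The case of the trivial group is the principal step of the proof (theorem \ref{sphere}):
\medskip

\textit{In any dimension $d\geq 2$, a normal isolated singularity whose contact boundary is the standard sphere is smooth.}
\medskip

We do not prove Shokurov's conjecture. Instead, we extract from the contact structure a second piece of information: some holomorphic disc through the singular point is a limit of discs which avoid it (section \ref{discs}). Combined with McLean's theorem, this makes the tangent bundle trivial on a finite covering of the punctured germ, and smoothness follows (section \ref{criterion}).

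It remains then to recover a finite unitary group from its action on the contact sphere. In section \ref{ages} we show that the age of each element is a contact invariant. In section \ref{class} we combine this with de Rham's theorem on rotations. Section \ref{examples} contains examples showing that the hypotheses are needed, and section \ref{quest} some questions.

\section{Generalities on contact boundaries} \label{gener}

All the germs we classify are normal, of dimension $d\geq2$. We use the same letter for a germ $(\X,0)$ and for a small representative, and we put $\X^*:=\X-\{0\}$. Smooth germs count as isolated singularities. Contact structures are cooriented, and contactomorphisms preserve the coorientations. We denote by $\Delta$ the open unit disc, by $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$ the Liouville form of a space $\C^n$, and by $S$ the unit sphere of $\C^d$, endowed with the contact structure $\ker\lambda$.

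Let $(\X,0)$ be an isolated singularity. Choose a finite map $f:(\X,0)\to(\C^n,0)$ which is an immersion on $\X^*$. For small $\epsilon>0$, the complex tangencies of the level $|f|=\epsilon$ form a contact structure. The resulting contact manifold $K(\X)$ is independent of the choices \cite{Va,CNP}. The proof uses interpolation and Gray's theorem, so it also works equivariantly for a finite group leaving $|f|$ invariant. By pulling back $f$, one sees that a finite map unramified outside $0$ induces a covering of contact manifolds.

\begin{defin}
A germ $(\X,0)$ is called \textbf{virtually isolated} if $\X=\widetilde{\X}/\Gamma$, where $\widetilde{\X}$ is a normal isolated singularity and $\Gamma$ is a finite group acting freely outside a subset of codimension at least 2. Its \textbf{contact boundary} is the contact orbifold $K(\X):=K(\widetilde{\X})/\Gamma$.
\end{defin}

Two such presentations are dominated by a third one, which is unramified over both of them outside $0$, by the purity of the branch locus. So $K(\X)$ depends only on the analytical type of $\X$.

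Every quotient singularity can be written $\Zc=\C^d/\Gamma$, where $\Gamma\subset U(d)$ is finite and \textit{small}, that is, without complex reflections \cite{Pr}. It is therefore virtually isolated, and $K(\Zc)=S/\Gamma$. Hirzebruch-Jung singularities correspond to diagonal groups $\Gamma$, and their pairs are given by (see \cite[section 4]{PP}):
\begin{equation}\label{pair}
\mathcal{W}=\{w\in\mathbf{Q}^d,\ \mathrm{diag}(e^{2\pi i w_1},\dots,e^{2\pi i w_d})\in\Gamma\},\qquad\sigma=\mathbf{R}_+^d.
\end{equation}

We will use McLean's theorem in the following form:

\begin{theor}\label{mclean} (McLean)
Let $(\X,0)$ be a normal isolated singularity with $K(\X)\simeq S$. Then $\X$ is $\mathbf{Q}$-Gorenstein and every exceptional divisor over $0$ has discrepancy at least $d-1$.
\end{theor}

Indeed, isolated singularities are algebraic \cite{Ar}. When $H^1(K(\X),\mathbf{Q})=0$ and the first Chern class of $K(\X)$ is torsion, \cite[theorem 1.1]{McL} gives a contact invariant which is twice the minimal discrepancy if the latter is non-negative, and which is negative otherwise. One compares $\X$ with a smooth germ. As noted in \cite{McL}, $\X$ is then $\mathbf{Q}$-Gorenstein by \cite[corollary 5.17]{BFFU}.

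\section{Holomorphic discs approaching the singular point} \label{discs}

In this section we construct the discs needed in the smoothness criterion. We use the method of Gromov, Eliashberg, Floer and McDuff \cite{McD}, which consists in capping the sphere and deforming projective lines. For the standard facts on $J$-holomorphic spheres, see \cite{MS}.

\begin{prop}\label{limit}
Let $(\X,0)$ be a normal isolated singularity with $K(\X)\simeq S$. Then there exist holomorphic maps $u_k:\Delta\to\X^*$ which converge locally uniformly to a non-constant map $\gamma:\Delta\to\X$ with $\gamma(0)=0$.
\end{prop}

\pf Embed $\X$ in $\C^n$ and put $\X^*_\epsilon:=\X^*\cap\{|z|\leq\epsilon\}$. By hypothesis, the boundary of $\X_\epsilon^*$ is identified with a star-shaped hypersurface $\Sigma\subset\C^d$ by a diffeomorphism preserving $\lambda$. Identify symplectically a large open ball containing $\Sigma$ with the complement of a hyperplane $H$ in $\mathbf{P}^d$. Using Liouville collars, replace the domain bounded by $\Sigma$ by $\X_\epsilon^*$. We get a connected non-compact symplectic manifold $(P,\Omega)$ containing $H$. On $P-H$ one has $\Omega=d\lambda$.

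Let $A\in H_2(P)$ be the class of a line of $H$, and $\kappa$ its area. Then $A\cdot H=1$ and $c_1(A)=d+1$. As $\Omega$ is exact outside $H$, its class is $\kappa$ times the dual class of $H$. So the area of any sphere lies in $\kappa\mathbf{Z}$.

Choose a compatible almost complex structure $J$ which is the given complex structure on $\X^*_{\epsilon/2}$ and on a small closed neighborhood $V$ of $H$, and which is generic on the remaining open set. A $J$-sphere of class $A$ is simple and meets $H$. If it lies in $V$, it is a projective line, hence regular. Otherwise it enters the set where $J$ is generic, and it is again regular. So the parametrized $J$-spheres of class $A$ form a manifold $\mathcal{M}$ of dimension $4d+2$. Consider the evaluation map between manifolds of dimension $4d$:
$$(\mathcal{M}\times\mathbf{P}^1\times\mathbf{P}^1)/PSL_2(\C)\longrightarrow P\times P.$$
Let $p\neq q$ be points of $H$. By positivity of intersections, a sphere of class $A$ through $p$ and $q$ lies in $H$, so it is the line $pq$. The nearby spheres are lines too. Hence $(p,q)$ is a regular value with exactly one preimage.

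Suppose that all the spheres of $\mathcal{M}$ stay in one compact subset of $P$. Since $\kappa$ is the least positive area, there is no bubbling, and the source of the evaluation map is compact. Its degree modulo 2 is 1, which is impossible because $P\times P$ is connected and non-compact. Therefore there are $u_k\in\mathcal{M}$ and $z_k\in\mathbf{P}^1$ such that $u_k(z_k)\to0\in\X$.

Fix $r<\epsilon/2$ which is a regular value of all the functions $|u_k|$. For large $k$, let $D_k$ be the component of $u_k^{-1}(\X^*\cap\{|z|<r\})$ containing $z_k$. We claim that $D_k$ is a disc. Its complement is a disjoint union of closed discs, and $u_k^{-1}(H)$ is a single point. If one of these discs $D'$ did not contain that point, we would have
$$0<\int_{D'}u_k^*\Omega=\int_{\partial D'}u_k^*\lambda=\frac14\int_{\partial D'}\partial_\nu|u_k|^2\,ds<0,$$
because the exterior normal $\nu$ of $D'$ points into $D_k$. This proves the claim.

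Identify conformally $(D_k,z_k)$ with $(\Delta,0)$ and write $u_k(t)=\sum_j a_{k,j}t^j$, with $a_{k,j}\in\C^n$. The boundary values and the bound on the area give:
$$\sum_j|a_{k,j}|^2=r^2,\qquad \pi\sum_j j|a_{k,j}|^2\leq\kappa.$$
So a subsequence of the coefficient sequences converges in $\ell^2$. The limit has norm $r$ and zero constant term. It defines the required map $\gamma$. \eop

\section{A smoothness criterion} \label{criterion}

In this section we prove the following result, which involves no contact geometry.

\begin{theor}\label{crit}
Let $(\X,0)$ be a normal isolated singularity with simply connected boundary. Suppose that:
\begin{itemize}
\item[(a)] there is a nowhere vanishing holomorphic $d$-form $\eta$ on $\X^*$, and every exceptional divisor over $0$ has discrepancy at least $d-1$;
\item[(b)] there exist maps $u_k$ and $\gamma$ as in proposition \ref{limit}.
\end{itemize}
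Then $(\X,0)$ is smooth.
\end{theor}

We will build a finite dimensional space of discs near $\gamma$, in the spirit of Drinfeld's model of the space of arcs \cite{Dr}. Discrepancies bound codimensions in it, as in Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY}. The argument may be seen as a local analog of the characterization of projective space by its rational curves \cite{CMS}. Li and Zhou \cite{LZ} related such characterizations to Shokurov's conjecture in the case of Fano cones.

We suppose that $0$ is a singular point and we look for a contradiction. Hypothesis (a) is used through the following lemma.

\begin{lemm}\label{order}
Let $B$ be a connected complex manifold and let $F:B\times\Delta\to\X$ be holomorphic and not identically $0$. Then $F^*\eta$ extends holomorphically to $B\times\Delta$. If moreover $F(B\times\{0\})=\{0\}$, then for all $b\in B$ and $v_1,\dots,v_d\in T_bB$, the function
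$$t\mapsto(F^*\eta)_{(b,t)}(v_1,\dots,v_d)$$
vanishes to order at least $d$ at $t=0$.
\end{lemm}

\pf Take a projective resolution $Y\to\X$ which is an isomorphism over $\X^*$, and whose fiber $E$ over $0$ is a simple normal crossings divisor. The form $\eta$ is holomorphic on $Y$, and $F$ lifts to a map $\widetilde F$ into $Y$ outside a subset of codimension 2. The first assertion follows from Hartogs' theorem.

For the second one it is enough to consider a general $b$. Near $(b,0)$ the lift is then defined and $\widetilde F^{-1}(E)=\{t=0\}$. Take coordinates centered at $\widetilde F(b,0)$ such that $E=\{y_1\cdots y_l=0\}$, with $l\geq1$. Up to a unit,
$$\eta=y_1^{a_1}\cdots y_l^{a_l}\,\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_l}{y_l}\wedge dy_{l+1}\wedge\dots\wedge dy_d,\qquad a_j\geq d.$$
For $j\leq l$, the function $y_j\circ\widetilde F$ is a unit times $t^{m_j}$, with $m_j\geq1$. Its logarithmic derivatives in the directions of $B$ are holomorphic. So the order of vanishing is at least $\sum m_ja_j\geq d$. \eop

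Take $\X$ closed in a small open ball of $\C^n$. By normality, the functions and the vector fields holomorphic on $\X^*$ extend to this ball. The flow of such a field preserves $\X$ and its singular point, hence also $\X^*$.

For a linear map $\pi:\C^n\to\C^d$, define a holomorphic function $h$ by
$$\pi^*(dx_1\wedge\dots\wedge dx_d)=h\,\eta.$$
Choose $\pi$ such that $h\circ\gamma\not\equiv0$. By a \textit{disc} we mean from now on a map to $\X$ which is holomorphic near $\overline\Delta$, and $\|\cdot\|$ denotes the supremum norm on $\overline\Delta$. After restricting and rescaling, $\gamma$ and the $u_k$ are discs, $\|u_k-\gamma\|\to0$, and neither $\gamma$ nor $h\circ\gamma$ vanishes for $0<|t|\leq1$.

Let $e$ be the order of $h\circ\gamma$ at $0$. For a disc $u$ close to $\gamma$, the function $h\circ u$ has $e$ zeros in $\overline\Delta$, all close to $0$. Denote by $q_u$ the monic polynomial of degree $e$ with these zeros. The next lemma is a version of Tougeron's implicit function theorem.

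\begin{lemm}\label{toug}
Let $u$ be a disc close to $\gamma$ and let $c$ be a $\C^d$-valued map, holomorphic near $\overline\Delta$, with $\|c\|$ small. Then there is a disc $\hat u$ such that
$$\pi\hat u=\pi u+(h\circ u)^2c,\qquad\hat u^{-1}(0)=u^{-1}(0),$$
and $\|\hat u-u\|=O(\|c\|)$, uniformly in $u$.
\end{lemm}

\pf By Cramer's rule, there are holomorphic vector fields $\xi_c$ on $\X^*$, depending linearly on $c\in\C^d$, such that $\pi(\xi_c)=hc$. Write
$$h(z+h(z)w)=h(z)(1+R(z,w)),$$
where $R$ is holomorphic and $R(z,0)=0$. Solve, with $t$ as a parameter, the equation
$$\frac{dw}{ds}=\frac{\xi_c(u+h(u)w)}{1+R(u,w)},\qquad w|_{s=0}=0.$$
The solution exists for $s\in[0,1]$, it is holomorphic in $t$ and it is $O(\|c\|)$. Put $u_s:=u+h(u)w$. The point $u_s(t)$ moves along an orbit of $\xi_{c(t)}$, so it stays in $\X^*$ or stays at $0$. Moreover,
$$\frac{d}{ds}\,\pi u_s=\frac{h(u)h(u_s)}{1+R}\,c=h(u)^2c.$$
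Take $\hat u:=u_1$. \eop

Put $M:=2e+d+1$. Let $\Pc\simeq\C^{dM}$ be the space of $\C^d$-valued polynomials of degree less than $M$. The restriction of $\pi$ to $\X$ is a local isomorphism along $\gamma(\partial\Delta)$. So, for small $p\in\Pc$, there is a unique holomorphic map $u_p$ from a fixed thin annulus around $\partial\Delta$ to $\X$ which is close to $\gamma$ and satisfies
$$\pi u_p=\pi\gamma+p.$$
It depends holomorphically on $p$. The vanishing of its negative Laurent coefficients defines a germ of analytic set $(\Ac,0)\subset(\Pc,0)$. For $p\in\Ac$, Cauchy's formula extends $u_p$ to a disc close to $\gamma$, which is holomorphic in $(p,t)$.

\begin{lemm}\label{lower}
The germ $(\Ac,0)$ has an irreducible component $\Cc$ of dimension at least $dM-e$.
\end{lemm}

\pf For a disc $u$ close to $\gamma$, divide by the monic polynomial $t^{M-2e}q_u^2$ of degree $M$:
\begin{equation}\label{div}
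\pi u-\pi\gamma=p(u)+t^{M-2e}q_u^2\,c(u),\qquad p(u)\in\Pc.
\end{equation}
By the integral formulae for division, $p(u)$ and $c(u)$ are $O(\|u-\gamma\|)$, and they vary holomorphically in holomorphic families. The quotient $q_u/(h\circ u)$ is uniformly bounded, by the maximum principle. Lemma \ref{toug} then gives a disc close to $\gamma$ whose projection is $\pi\gamma+p(u)$. So $p(u)\in\Ac$, and $u_{p(u)}$ avoids $0$ if $u$ does.

Let $\Cc$ be a component containing infinitely many of the points $p(u_k)$. Avoiding $0$ is an open condition on discs. Hence there is a small $p\in\Cc$, lying on no other component, such that $u:=u_p$ avoids $0$.

The map $\pi$ identifies the holomorphic sections of $u^*T\X^*$ with a subspace of codimension $e$ of $\mathcal{O}(\overline\Delta)^d$, because its determinant is $h\circ u$. Let $L$ be the intersection of this subspace with $\Pc$. Then $\dim L\geq dM-e$.

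Choose holomorphic vector fields $\zeta_j$ generating $T\X^*$. The section corresponding to $v\in L$ can be written $\sum_j f_j(v,t)\zeta_j(u(t))$, with $f_j$ linear in $v$ and holomorphic in $t$. For small $v$, let $u^v(t)$ be the image of $u(t)$ by the time-one flow of $\sum_jf_j(v,t)\zeta_j$. Differentiate (\ref{div}) along this family at $v=0$. As $c(u)=0$, we find that the differential of $v\mapsto p(u^v)\in\Ac$ is the inclusion of $L$ in $\Pc$. So $\dim\Cc\geq\dim L$. \eop

Define $\ev:\Cc\to\X$ by $\ev(p):=u_p(0)$, and put $\Cc_0:=\ev^{-1}(0)$, with its reduced structure. This set contains $p=0$, which corresponds to $\gamma$.

\begin{lemm}\label{equal}
The set $\Cc_0$ has pure codimension $d$ in $\Cc$. At each of its smooth points, there are tangent vectors $v_1,\dots,v_d$ such that $\eta(\partial_{v_1}u_p(t),\dots,\partial_{v_d}u_p(t))$ vanishes to order exactly $d$ at $t=0$.
\end{lemm}

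\pf Let $T\subset\Pc$ be the tangent space at a smooth point $p$ of $\Cc_0$, and put $u:=u_p$. For $v_1,\dots,v_d\in T$ we have $\pi(\partial_{v_j}u_p)=v_j$, hence:
\begin{equation}\label{minor}
\det(v_1(t),\dots,v_d(t))=h(u(t))\,\eta(\partial_{v_1}u_p(t),\dots,\partial_{v_d}u_p(t)).
\end{equation}
By lemma \ref{order}, all these polynomials are divisible by $t^dq_u$. Let $Q$ be the quotient of $\C[t]^d$ by the submodule generated by $T$. Its dimension $\ell$ is the degree of their greatest common divisor, and is infinite if they all vanish. So $\ell\geq e+d$.

Let $Q_j\subset Q$ be the image of the polynomials of degree less than $j$. If $Q_{j+1}=Q_j$, then $Q_j$ is a submodule containing the generators, so $Q_j=Q$. Therefore $\dim\Pc/T\geq\dim Q_M\geq\min(M,\ell)$.

On the other hand, the point $0\in\X$ is the zero set of $d$ functions. With lemma \ref{lower} we get:
$$dM-e-d\ \leq\ \dim\Cc-d\ \leq\ \dim T\ \leq\ dM-\min(M,\ell).$$
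As $M>e+d$, this forces $\ell=e+d$ and equality everywhere. The greatest common divisor is then $t^dq_u$. One of the polynomials (\ref{minor}) has the same order at $0$ as it, which proves the second assertion. \eop

We now use the velocities of $d$ discs through a variable point of $\X$ as a multivalued frame.

\begin{lemm}\label{frame}
There is a finite surjective morphism $\nu:(W,w)\to(\X,0)$ from a normal germ such that $\nu^*T\X^*$ is trivial on $W-\{w\}$.
\end{lemm}

\pf Choose a smooth point of $\Cc_0$ and a linear map $\beta:\Pc\to\C^m$ which gives local coordinates on $\Cc_0$ at this point. The map $(\ev,\beta):\Cc\to\X\times\C^m$ is finite there. By lemma \ref{equal}, its source and its target have the same dimension. After shrinking, it is a ramified covering of $\X\times B$, where $B$ is a polydisc identified with $\Cc_0$. It is unramified outside a hypersurface $\{D=0\}$, which we take to contain $\{0\}\times B$.

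Choose a holomorphic arc $x(s)$ in $\X$ with $x(0)=0$ and $D(x(s),b)\not\equiv0$. After replacing $B$ by a small polydisc around a general point, $D(x(s),b)$ is a power of $s$ times a unit. After replacing $s$ by one of its powers, the induced covering has a section over $s\neq0$. This section extends to $s=0$ by Riemann's theorem. We get a holomorphic map $p(s,b)\in\Cc$ such that
$$\ev(p(s,b))=x(s),\qquad\beta(p(s,b))=b.$$
Put $F(s,b,t):=u_{p(s,b)}(t)$ and, for $s\neq0$,
$$\tau(s,b):=\partial_tF(s,b,0)\in T_{x(s)}\X^*.$$

Fix $b_0\in B$. Let $\partial_1,\dots,\partial_d$ be the directions in $B$ given by lemma \ref{equal} at $p(0,b_0)$. By lemma \ref{order}, the function $G(s,t):=(F^*\eta)_{(s,b_0,t)}(\partial_1,\dots,\partial_d)$ is holomorphic. The coefficient of $t^d$ in $G(0,t)$ is non-zero. For $s\neq0$, the point $F(s,b,0)=x(s)$ is smooth and independent of $b$, so that
$$G(s,t)=t^d\,\eta(\partial_1\tau(s,b_0),\dots,\partial_d\tau(s,b_0))+O(t^{d+1}).$$
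Hence $\eta(\partial_1\tau(s,b_0),\dots,\partial_d\tau(s,b_0))$ has a non-zero limit when $s\to0$.

This expression is a mixed derivative, with respect to $b_1,\dots,b_d$, of
$$g(s;b_1,\dots,b_d):=\eta(\tau(s,b_1),\dots,\tau(s,b_d)).$$
If $g$ tended to $0$ with $s$ for all values of the $b_j$, its Laurent coefficients in $s$ of non-positive order would vanish identically, and so would those of its derivatives. So we can fix $b_1,\dots,b_d$ such that $g$ does not tend to $0$.

Consider the space, finite over $\X$:
$$\{(p_1,\dots,p_d)\in\Cc^d,\ \ \beta(p_j)=b_j,\ \ \ev(p_1)=\dots=\ev(p_d)\}.$$
It contains the arc $(p(s,b_1),\dots,p(s,b_d))$. At the points of this arc with $s\neq0$, its projection to $\X$ is a local isomorphism. So the arc lies in a $d$-dimensional irreducible component of the germ of this space at $s=0$, and it lifts to the normalization $(W,w)$ of that component. The projection $\nu:W\to\X$ is finite and surjective.

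The vectors $u_{p_j}'(0)$ define $d$ holomorphic sections of $\nu^*T\X^*$ on $W-\{w\}$. By normality, the function $\eta(u_{p_1}'(0),\dots,u_{p_d}'(0))$ extends holomorphically to $w$. Along the arc it equals $g$, so its value at $w$ is non-zero. The sections form therefore a frame near $w$. \eop

\textbf{Proof of theorem \ref{crit}: } Replace $W$ by its normalization in a Galois closure. Then $\X=W/G$ for a finite group $G$, and $\nu^*T\X^*$ is still trivial. The germs of its sections on $W-\{w\}$ form a free $\mathcal{O}_{W,w}$-module $\mathcal{F}$ of rank $d$, on which $G$ acts. By averaging, the surjection $\mathcal{F}\to\mathcal{F}/\mathfrak{m}_w\mathcal{F}$ has a $\C$-linear equivariant section. Its image $V$ is a representation of $G$, and any basis of $V$ is a frame near $w$.

An element of $G$ which fixes a point $y\neq w$ acts trivially on the fiber $T_{\nu(y)}\X^*$. So it lies in the kernel $G_0$ of the representation $V$. It follows that $(W-\{w\})/G_0\to\X^*$ is a connected unramified covering with group $G/G_0$. As $\X^*$ is simply connected, $G_0=G$. The frame descends to $\X^*$, which shows that the tangent sheaf of $\X$ is free.

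By (a), the germ $\X$ is log terminal. But a log terminal variety with locally free tangent sheaf is smooth \cite[theorem 6.1]{GKKP}. This is the required contradiction. \eop

\begin{theor}\label{sphere}
A normal isolated singularity $(\X,0)$ with $K(\X)\simeq S$ is smooth.
\end{theor}

\pf By theorem \ref{mclean}, $\X$ is $\mathbf{Q}$-Gorenstein and its discrepancies are at least $d-1$. Its index one covering is unramified over the simply connected space $\X^*$, so its index is 1. This gives hypothesis (a) of theorem \ref{crit}. Proposition \ref{limit} gives hypothesis (b). \eop

\section{The contact invariance of ages} \label{ages}

In this section we attach a contact invariant to each element of a finite unitary group. Write $g\in U(d)$ as $e^{2\pi i\Theta}$, where $\Theta$ is Hermitian with eigenvalues $\theta_j\in[0,1)$. The \textit{age} of $g$ is $\age(g):=\theta_1+\dots+\theta_d$.

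\begin{prop}\label{age}
Let $g,g'\in U(d)$ have finite order. If $\phi g=g'\phi$ for some contactomorphism $\phi$ of $S$, then $\age(g)=\age(g')$.
\end{prop}

For free actions, the relation between ages and indices of Reeb orbits is known (see \cite{MR,AMM}). We give a direct variational proof, modelled on the minimax of Hofer and Zehnder \cite{HZ}, which does not need the action to be free.

We denote by $x\cdot y$ the real scalar product of $\C^d$, and we write Hamilton's equation $\dot x=i\nabla H$. For a path $\Psi:[0,2\pi]\to Sp(2d)$ starting at the identity, $\mu(\Psi)$ denotes the lower semicontinuous Conley-Zehnder index. We use the following classical facts (see \cite{AZ,CZ} and \cite[chapters 4--6]{Lo}).

\begin{itemize}
\item[(I)] The index is invariant under conjugation and additive under direct sums. For $d=1$, $\mu(e^{i\alpha t})=2\lceil\alpha\rceil-1$. Multiplication by a loop $\Lambda$ adds twice the winding number of $\det_\C\Lambda$. Here $\det_\C$ is the determinant of the complex linear part of a matrix; it does not vanish on $Sp(2d)$.

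\item[(II)] Let $H(t,y)$ be smooth, $2\pi$-periodic in $t$, with bounded Hessian. Its periodic orbits are the critical points of
$$I(y)=\frac1{2\pi}\int_0^{2\pi}\Big(-\frac12\,i\dot y\cdot y-H(t,y)\Big)dt.$$
Split a loop as $y=z+y^-+y^+$, according to the Fourier modes $|k|\leq N$, $k<-N$ and $k>N$. For large $N$, the function $a(z):=\min_{y^+}\max_{y^-}I(y)$ is of class $C^2$. Its critical points correspond to those of $I$, with the same critical values. The Morse index of such a point is $d(2N+1)+\mu(\Psi)$, where $\Psi$ is the linearized flow along the orbit.
\end{itemize}

\textbf{Proof of proposition \ref{age}: } Write $\phi^*\lambda=\rho^{-2}\lambda$ on $S$, with $\rho>0$. The formula $\Phi(sz):=s\rho(z)\phi(z)$, for $s\geq0$ and $z\in S$, defines a homeomorphism of $\C^d$. It is a symplectomorphism outside $0$, and $\Phi g=g'\Phi$. If $g$ fixes a point $z\neq0$, then $D\Phi(z)$ conjugates $g$ to $g'$, and so does the unitary factor of its polar decomposition. We may therefore suppose that $1$ is an eigenvalue of neither $g$ nor $g'$. By symmetry, it is enough to prove that $\age(g)\leq\age(g')$.

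Choose a smooth non-decreasing function $f:[0,\infty)\to[-C,0]$, equal to $-C$ near $0$ and to $0$ on $[1,\infty)$. The constant $C$ will be large. Put
$$H_0(x):=f(|x|^2/2),\qquad H_1:=H_0\circ\Phi^{-1}.$$
The function $H_1$ is smooth and $g'$-invariant. It vanishes outside a ball whose radius $r$ does not depend on $C$. Write $g'=e^{2\pi i\Theta'}$. The substitution $x_1=e^{i\Theta't}y$ identifies the orbits of $H_1$ such that $x_1(2\pi)=g'x_1(0)$ with the periodic orbits of
$$H(t,y):=H_1(e^{i\Theta't}y)-\tfrac12\,\Theta'y\cdot y.$$

\textit{Step 1: $H$ has a non-zero periodic orbit of index at most $-d$.}

The functional $I$ is the sum of a term with values in $[0,C]$ and of the quadratic form $Q(y)=\frac12\sum_{k,j}(k+\theta'_j)|y_{k,j}|^2$. This form is negative on the modes $k<0$ and positive on the modes $k\geq0$. One has $I(0)=C$.

Fix $v\in\C^d$ with $|v|=2r$. Consider a loop $y=v+y_-$, where $y_-$ has only negative modes. Let $s$ be the mean of $|y_-|^2$, and let $\delta$ be the proportion of the times at which $|y(t)|>r$. As $v$ is the mean of $y$, the Cauchy-Schwarz inequality gives $2r\leq r+\sqrt{\delta(s+4r^2)}$. With $\varepsilon:=\frac12\min_j(1-\theta_j')$, we get:
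$$I(y)\leq2r^2-\varepsilon s+C\Big(1-\frac{r^2}{s+4r^2}\Big)\leq C+(2+4\varepsilon)r^2-2r\sqrt{\varepsilon C}.$$
Fix $C$ such that the right-hand side is at most $C-2$, then fix $N$ as in (II).

The function $a$ differs from $Q$ by a bounded function with bounded gradient. The negative space $E^-$ of $Q$ in the modes $|k|\leq N$ has dimension $2dN$. By the previous estimate, $a\leq C-2$ on $v+E^-$. For large $R$, a large ball of $v+E^-$ defines a class in
$$H_{2dN}(\{a<C-1\},\{a\leq-R\}).$$
This class is non-zero, because it projects to a generator of $H_{2dN}(E^-,E^--\{0\})$. The same holds for the Morse functions $C^2$-close to $a$, which have therefore a critical point of index $2dN$ below the level $C-1$. These points stay bounded. In the limit we get a critical point of $a$ with value at most $C-1$ and Morse index at most $2dN$. It is not the origin.

Let $x_1$ be the corresponding orbit of $H_1$, and $\Psi_1$ the linearized flow of $H_1$ along it. By (II):
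\begin{equation}\label{upper}
\mu(e^{-i\Theta't}\Psi_1(t))\leq-d.
\end{equation}

\textit{Step 2: the corresponding orbit of $H_0$ has index at least $-d$.}

The orbit $x_0:=\Phi^{-1}(x_1)$ has the form $e^{i\alpha t}z$, where $z\neq0$, $\alpha\geq0$ and $gz=e^{2\pi i\alpha}z$. Its linearized flow is
$$\Psi_0(t)\xi=e^{i\alpha t}\big(\xi+tf''(|z|^2/2)\,(z\cdot\xi)\,iz\big).$$
Take an orthogonal basis of eigenvectors of $\Theta$ starting with $z$. Then $e^{-i\Theta t}\Psi_0(t)$ is a direct sum of $d$ paths. For $j\geq2$, the $j$-th one is $e^{i(\alpha-\theta_j)t}$. Its index is at least $-1$, as $\alpha-\theta_j>-1$. The first one is the product of a shear by the loop $e^{i(\alpha-\theta_1)t}$, whose winding number is a non-negative integer. The shear has conjugates arbitrarily close to the constant path, so its index is at least $-1$ by semicontinuity. Hence:
\begin{equation}\label{low}
\mu(e^{-i\Theta t}\Psi_0(t))\geq-d.
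\end{equation}

\textit{Step 3: comparison of the two indices.}

Put $\Lambda(t):=e^{-i\Theta't}D\Phi(x_0(t))e^{i\Theta t}$. It is a closed path, because $D\Phi(gx)g=g'D\Phi(x)$. Moreover,
$$e^{-i\Theta't}\Psi_1(t)=\Lambda(t)\,e^{-i\Theta t}\Psi_0(t)\,\Lambda(0)^{-1}.$$
As $\C^d-\{0\}$ is simply connected, $\det_\C D\Phi$ has a continuous argument $\vartheta$ on it. The difference $\vartheta(gx)-\vartheta(x)$ is constant modulo $2\pi$, hence constant. It is zero because $g$ has finite order. So the winding number of $\det_\C\Lambda$ is $\tr\,\Theta-\tr\,\Theta'$. By (I), (\ref{upper}) and (\ref{low}):
$$-d+2(\age(g)-\age(g'))\leq-d.$$
This is the required inequality. \eop

\section{The contact classification\\of Hirzebruch-Jung singularities} \label{class}

In this section we prove the main theorem. We first recall:

\begin{theor}\label{rham} (de Rham \cite{dR})
Two rotations of a sphere which are conjugate by a diffeomorphism are conjugate in the orthogonal group.
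\end{theor}

This determines the real part of the character of a unitary group. The ages determine its imaginary part, by an argument with $L$-functions of the kind used by Morrison and Stevens \cite{MSt}.

\begin{theor}\label{conj}
Let $\Gamma,\Gamma'\subset U(d)$ be finite groups and let $\phi$ be a contactomorphism of $S$ such that $\phi\Gamma\phi^{-1}=\Gamma'$. Then there exists $T\in U(d)$ such that $\phi g\phi^{-1}=TgT^{-1}$ for all $g\in\Gamma$.
\end{theor}

\pf Put $\chi(g):=\tr(g)-\tr(\phi g\phi^{-1})$. As unitary representations are determined by their characters, we must show that $\chi=0$. By theorem \ref{rham}, $\chi$ is purely imaginary, so $\chi(g^{-1})=-\chi(g)$.

We argue by induction on the order $n$ of $g$. The case $n\leq2$ is clear. Let $n\geq3$ and put $U:=(\mathbf{Z}/n\mathbf{Z})^*$. By induction, $\chi(g^j)=0$ if $j\notin U$. For a unitary matrix $k$ with $k^n=1$, the finite Fourier expansion of the fractional part gives:
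$$\age(k)=\frac{d(n-1)}{2n}+\frac1{2n}\sum_{j=1}^{n-1}\tr(k^j)\Big(i\cot\frac{\pi j}n-1\Big).$$
Apply this to $g^a$ and to $\phi g^a\phi^{-1}$. By proposition \ref{age} and the oddness of $\chi$,
$$\sum_{j\in U}\chi(g^{aj})\cot\frac{\pi j}n=0,\qquad\forall\,a\in U.$$
Multiply by $\overline{\psi}(a)$, where $\psi$ is a character of $U$, and sum over $a$:
$$\Big(\sum_{b\in U}\chi(g^b)\overline\psi(b)\Big)\Big(\sum_{j\in U}\psi(j)\cot\frac{\pi j}n\Big)=0.$$
If $\psi$ is odd, primitive or not, the partial fraction expansion of the cotangent shows that the second factor is $\frac{2n}{\pi}L(1,\psi)$. It is non-zero by Dirichlet's theorem, so the first factor vanishes. If $\psi$ is even, the first factor vanishes because $\chi$ is odd. So the function $b\mapsto\chi(g^b)$ is zero on $U$, and $\chi(g)=0$. \eop

Our main result is:

\begin{theor}\label{mthm}
Let $(\Zc,0)$ be a quotient singularity and let $(\X,0)$ be a virtually isolated normal germ. They are analytically isomorphic if and only if $K(\X)$ and $K(\Zc)$ are isomorphic as contact orbifolds.
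\end{theor}

\pf The direct implication was seen in section \ref{gener}. Conversely, write $\Zc=\C^d/\Gamma$ with $\Gamma$ small, and let $\widetilde\X\to\X$ be a presentation of $\X$. The connected manifold $K(\widetilde\X)$ is an orbifold covering of $K(\X)\simeq S/\Gamma$. So its fundamental group is finite, and its universal covering is the contact manifold $S$. By the Grauert-Remmert theorem, the universal covering of $\widetilde\X^*$ extends to a finite morphism $\widehat\X\to\widetilde\X$, where $\widehat\X$ is a normal isolated singularity with $K(\widehat\X)\simeq S$. By theorem \ref{sphere}, $\widehat\X$ is smooth.

The morphism $\widehat\X\to\X$ is unramified over the smooth part of $\X$. The preimage of this part is simply connected, as its complement has codimension at least 2. So the morphism is Galois. By Cartan's linearization, $\X\simeq\C^d/\Gamma'$ for a small group $\Gamma'\subset U(d)$.

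The isomorphism $S/\Gamma\simeq S/\Gamma'$ lifts to the universal orbifold coverings. We get a contactomorphism of $S$ conjugating $\Gamma$ to $\Gamma'$. By theorem \ref{conj}, these groups are conjugate in $U(d)$. \eop

\begin{corollary}\label{HJ}
Two Hirzebruch-Jung singularities have isomorphic contact boundaries if and only if the maximal simplicial pairs defining them are isomorphic.
\end{corollary}

\pf Isomorphic pairs define isomorphic germs. Conversely, the previous proof shows that the two small diagonal groups are conjugate in $U(d)$. Equivalent diagonal representations differ by a permutation of the coordinates, so the pairs (\ref{pair}) are isomorphic. \eop

\noindent\textbf{Remark: } Complex conjugation normalizes every finite diagonal group and reverses the coorientation of $S$. So coorientations may be ignored when $\Zc$ is a Hirzebruch-Jung singularity. For free actions, the corollary classifies the canonical contact lens spaces: $L(n;q_1,\dots,q_d)$ and $L(n;q'_1,\dots,q'_d)$ are contactomorphic if and only if their weights agree modulo $n$, up to a permutation and to multiplication by a common unit.

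\section{Three examples} \label{examples}

We denote by $\frac1n(q_1,\dots,q_d)$ the quotient of $\C^d$ by the group of $n$-th roots of unity acting with weights $q_1,\dots,q_d$. Conjugating one coordinate changes the sign of one weight and induces a diffeomorphism of the boundaries.
\medskip

\textbf{1.} \textit{The oriented smooth boundary is not enough.} For $d\geq3$, consider $\frac13(1,\dots,1)$ and $\frac13(1,\dots,1,-1,-1)$. Their boundaries are diffeomorphic as oriented manifolds. The germs are not isomorphic, because only the first group consists of scalar matrices. So question 1 of \cite{PP} has a negative answer in every dimension $d\geq3$. Gorenstein examples appear in \cite{AMM}.
\medskip

\textbf{2.} \textit{Adding the Chern classes is not enough.} Consider
$$\tfrac1{15}(1,1,2,4,8)\quad\mbox{and}\quad\tfrac1{15}(1,-1,-2,-4,-8).$$
Conjugating the last four coordinates gives an orientation preserving diffeomorphism of the boundaries. The Chern classes of the contact structure are the elementary symmetric functions of the weights modulo 15 (see \cite{AMM}). The two lists of weights agree up to order modulo 3, and also modulo 5. So the diffeomorphism preserves all the Chern classes. But only the first list has a repeated weight modulo 15. The germs are therefore not isomorphic, and by corollary \ref{HJ} their boundaries are not contactomorphic. This contrasts with the case of prime order treated in \cite{AMM}.
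\medskip

\textbf{3.} \textit{The cone must be simplicial.} The rational normal scrolls of types $(2,2)$ and $(1,3)$ in $\mathbf{P}^5$ belong to one smooth family, defined by the extensions of $\mathcal{O}(3)$ by $\mathcal{O}(1)$ on $\mathbf{P}^1$. By Gray's theorem, the cones over them have contactomorphic boundaries (compare Lerman \cite{Le}). These cones are normal toric isolated singularities. They are not isomorphic, since their projectivized tangent cones are the Hirzebruch surfaces $\mathbf{F}_0$ and $\mathbf{F}_2$. So corollary \ref{HJ} does not extend to all toric germs, and the contact structure is not sufficient for question 4 of \cite{PP}.

\section{Questions} \label{quest}

The discs of hypothesis (b) in theorem \ref{crit} were obtained by symplectic methods. In view of Shokurov's conjecture, we ask:
\medskip

\textbf{Question 1} \textit{Does every isolated log terminal singularity contain a non-constant disc through the singular point which is a limit of discs avoiding it?}
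\medskip

For non-isolated singularities, our proof uses the smoothness of the contactomorphism in the orbifold charts along the singular locus.
\medskip

\textbf{Question 2} \textit{Does corollary \ref{HJ} remain true for a homeomorphism of the boundaries which is only supposed to be a contactomorphism between their smooth parts?}

\end{document}
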